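\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\QQ{{\mathbb Q}}
\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}_p}
\def\fp{{\mathfrak p}}
\def\cA{{\mathcal A}}
\def\cR{{\mathcal R}}
\def\cG{{\mathcal G}}
\def\GL{{\mathrm{GL}}}
\def\PGL{{\mathrm{PGL}}}
\def\SL{{\mathrm{SL}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title[Irreducibility over arbitrary number fields]{Galois Representations of $\GL(4)$: Irreducibility over Arbitrary Number Fields and Global Monodromy}
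\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL(4)$ that is not essentially self-dual and whose Hecke eigenvalues lie in a number field. We show that every $p$-adic Galois representation attached to $\pi$ is irreducible. The base field, the prime and the archimedean components are arbitrary. This removes the hypotheses ``totally real'' and ``regular'' from a theorem of Shavali. We also restrict the self-dual representations for which irreducibility could fail. Finally, for primitive regular algebraic $\pi$ over totally real and CM fields, we construct one group over a number field that gives the derived monodromy groups at all primes.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Let $K$ be a number field. Under the conjectural correspondence between algebraic automorphic representations of $\GL_n(\AA_K)$ and $p$-adic representations of $\Gamma_K=\mathrm{Gal}(\overline K/K)$, isobaric sums go to direct sums. The Galois representation of a cuspidal representation should therefore be irreducible, whatever the field, the weight and the prime.

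A second prediction compares different primes. If the Galois representations come from a motive, then their connected monodromy groups over $\QQ_p$ should all be base changes of one group over $\QQ$, the Mumford--Tate group. This paper studies both predictions for $n\le4$.
\smallskip

\noindent\textbf{Main results.}
We begin with earlier work. If $K$ is totally real or CM and $\pi$ is regular algebraic and cuspidal (RAC), Galois representations were constructed in \cite{HLTT,Sch}. For polarized $\pi$ there are many irreducibility theorems valid at a large set of primes; see \cite{CG,BLGGT,PT,FW,Dai}. In particular, Hui \cite{Hui23} treats all but finitely many primes when $n\le6$. Without polarization, B\"ockle and Hui \cite{BH1} proved irreducibility at every prime for $n=3$ and $K$ totally real.

Building on their work and on \cite{Ra13,CG}, Shavali \cite[Theorem A]{Shav} proved the same for $n=4$, when $K$ is totally real and $\pi$ is RAC and not essentially self-dual. His proof uses the Galois representations of an auxiliary form on $\GL_3$ over a quadratic extension of $K$. He remarks that it should extend to other fields once Galois representations have been constructed over all number fields.

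Our first theorem needs no Galois representation other than the given one, and no regularity. Call a semisimple $p$-adic representation \emph{arithmetic} if its Frobenius characteristic polynomials have coefficients in one number field, or if its Hodge--Tate--Sen weights are all integers. The following combines Corollary \ref{mainIrr} and Theorem \ref{selfdual}.
\medskip

\noindent\textbf{Theorem A.}
\emph{Let $K$ be any number field, let $\pi$ be any cuspidal automorphic representation of $\GL_n(\AA_K)$ with $n\le4$, and let $\rho$ be an arithmetic $p$-adic representation attached to $\pi$. If $\pi$ is not essentially self-dual, then $\rho$ is irreducible. More precisely, if $\rho$ is reducible, then one of the following holds.
\begin{enumerate}
\item $n=3$ and $\pi$ is a twist of an adjoint lift from $\GL_2$.
\item $n=4$, $\pi$ has no self-twist, and $\pi$ is either a tensor product from $\GL_2\times\GL_2$ or primitive symplectic. Moreover $\rho$ is the sum of two irreducible two-dimensional representations with the same determinant, neither of which is automorphic.
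\end{enumerate}}
\medskip

Here \emph{primitive symplectic} means that $\pi$ is a transfer from $\mathrm{GSp}_4$, has no self-twist, and is not a twist of a symmetric cube. Theorem A has the following consequences for Galois representations that are known to exist (Corollary \ref{applications}).
\begin{itemize}
\item[--] Over a totally real or CM field, a RAC representation of $\GL_4$ that is not primitive symplectic has irreducible Galois representations at every prime.
\item[--] The same conclusion holds for the weakly regular, odd, essentially conjugate self-dual representations of $\GL_4$ studied in \cite{FP}, provided that they are not essentially self-dual. These may have repeated Hodge--Tate weights.
\end{itemize}

The statement that one would most like is Theorem A with no exceptions, and we do not prove it. In the regular algebraic case, what we leave open is the primitive symplectic type. Remark \ref{limit} explains the obstruction.

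We turn to monodromy. For a RAC representation $\pi$, let $G_p/\QQ_p$ be the Zariski closure of the image of $\rho_{\pi,p}=\prod_{\fp\mid p}\rho_{\pi,\fp}$. Over totally real fields, Shavali \cite[Theorem B and \S7]{Shav} describes the derived group of $G_p^\circ$ as $\Res_{F_p/\QQ_p}H_p$. Here $F$ is the field fixed by the extra-twists of $\pi$, and $H_p$ is constructed separately for each $p$. He expects the groups $H_p$ to come from one group over $F$. We prove this in the non-self-dual case, and we allow CM fields (Theorem \ref{global}).
\medskip

\noindent\textbf{Theorem B.}
\emph{Let $K$ be totally real or CM, let $n\in\{3,4\}$, and let $\pi$ be a RAC representation of $\GL_n(\AA_K)$ that is not essentially self-dual, has no self-twist, and is not monomial. Let $F$ be the field fixed by its extra-twists. There is an outer form $H$ of $\SL_n$ over $F$ such that
\[
(G_p^\circ)^{\mathrm{der}}\simeq(\Res_{F/\QQ}H)\times_\QQ\QQ_p\qquad\text{for every prime }p.
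\]}

For totally real $K$ and $n=4$ the last hypothesis follows from the others (Remark \ref{monomial}). We do not show that the real forms of $H$ are those predicted by Hodge theory.
\medskip

\noindent\textbf{Methods.}
As in \cite{BH1,Shav}, the determinant of a summand of $\rho$ comes from a Hecke character. After this step the non-self-dual case is a problem about Satake parameters. A one-dimensional summand is treated by an exterior power identity, as in \cite{CG,BH1,Shav}.

The new point concerns two summands of dimension two, with determinants $\chi$ and $\eta$. Duality twists these summands by $\chi^{-1}$ and $\eta^{-1}$, so a combination of $\pi$ and $\pi^\vee$ cancels either one. This gives
\[
(\pi-\eta\pi^\vee)(\pi-\chi\pi^\vee)=(\wedge^2\pi-\chi-\eta)(1-\eta/\chi)(1-\chi/\eta).
\]
We sum the orders of the poles at $s=1$ over a whole coset of twists by powers of $\eta/\chi$. The right side then contributes zero, and this forces $\pi$ to be essentially self-dual. The argument replaces the exterior cube $L$-function of $\GL_6$ and the auxiliary form on $\GL_3$ used in \cite{Shav}.

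For Theorem B we show that the local groups are inner forms of one quasi-split group, and that almost all of them are quasi-split. We then use a real place to remove the obstruction to gluing them. This strategy follows Hui's work on rationality of monodromy groups \cite{Hui18,HuiRat}.
\medskip

\noindent\textbf{The structure of this paper.}
Sections \ref{prelim} and \ref{locally} collect the automorphic and Galois inputs. Section \ref{nsd} proves Theorem A in the non-self-dual case. Section \ref{sd} treats self-dual representations and gives the applications. Section \ref{Lie} computes the monodromy over $\Qb$, and Section \ref{big} proves Theorem B.
\medskip

\noindent\textbf{Notations.}
\begin{itemize}
\item[--] ``Almost all'' means all but finitely many. We write $q_v$ for the norm of a finite place $v$, $t_v(\pi)$ for the Satake class, and $\omega_\pi$ for the central character. For a Hecke character we write $\chi(v)=t_v(\chi)$.
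\item[--] Galois representations are continuous, semisimple, unramified almost everywhere, and have coefficients in $\Qb$. Fix $\iota:\Qb\simeq\CC$. We say that $\rho$ is \emph{attached} to an isobaric representation $\pi$ if $\iota\rho(\mathrm{Frob}_v)$ and $t_v(\pi)$ have the same characteristic polynomial for almost all $v$. We then call $\rho$ \emph{automorphic}. The representations of \cite{HLTT,Sch,FP} are attached in this sense to $\pi\otimes|\det|^{(1-n)/2}$. This twist affects none of our conditions on duality or self-twists.
\item[--] A \emph{self-twist} of $\pi$ is a character $\xi\ne1$ with $\pi\otimes\xi\simeq\pi$, and likewise for $\rho$. On $\GL_2$, \emph{dihedral} means having a self-twist. We call $\pi$ \emph{essentially self-dual} if $\pi\simeq\pi^\vee\otimes\mu$ for a Hecke character $\mu$. We call it \emph{monomial} if almost all its Satake classes are those induced from a Hecke character of an extension of degree $n$.
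\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Automorphic background}
The next three theorems hold over every number field. We also use strong multiplicity one freely.

\begin{theo}[\cite{JS,Shah}]\label{RS}
Let $\pi_1,\pi_2$ be unitary cuspidal representations of general linear groups, and let $S$ be a sufficiently large finite set of places. The eigenvalues of $t_v(\pi_1)$ have absolute value less than $q_v^{1/2}$, and $\sum_{v\notin S}|\tr t_v(\pi_1)|^2q_v^{-s}$ converges for $s>1$. The function $L^S(s,\pi_1\times\pi_2^\vee)$ is meromorphic. At $s=1$ it has a simple pole if $\pi_1\simeq\pi_2$, and otherwise it is holomorphic and non-zero.
\end{theo}

\begin{theo}[\cite{GJ,KS,Kim}]\label{lifts}
Let $f$ and $\pi$ be unitary cuspidal representations of $\GL_2$ and $\GL_4$. There are isobaric sums $\Sym^2f$, $\Sym^3f$ and $\wedge^2\pi$ of unitary cuspidal representations with the expected Satake classes at almost all places. The lift $\Ad f=\Sym^2f\otimes\omega_f^{-1}$ is cuspidal exactly when $f$ is not dihedral. If $f$ is dihedral, then $\Sym^3f$ is not cuspidal.
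\end{theo}

\begin{theo}\label{classification}
\begin{enumerate}
\item \textup{(\cite{Ra14})} A self-dual cuspidal representation of $\GL_3$ with trivial central character is $\Ad f$ for a non-dihedral cuspidal $f$.
\item \textup{(\cite[Theorem 1.1]{AR})} An essentially self-dual cuspidal representation of $\GL_4$ without self-twist is, up to twist, a tensor product $f\boxtimes g$ of cuspidal representations of $\GL_2$, an Asai transfer from a quadratic extension, or the transfer of a globally generic cuspidal representation of $\mathrm{GSp}_4$.
\end{enumerate}
\end{theo}

\subsection{Preliminary lemmas}
Let $\cR$ be the ring of families $x=(x_v)_v$, indexed by the finite places, with $x_v$ in the group ring $\ZZ[\CC^\times]$. We identify families that agree at almost all places. Inversion in $\CC^\times$ induces a ring involution $x\mapsto x^\vee$.

A finite multiset in $\CC^\times$ is an element of $\ZZ[\CC^\times]$. So the eigenvalues of Satake classes, or of Frobenius elements, assign a class in $\cR$ to each automorphic or Galois representation. We denote it by the same letter. Direct sums and tensor products become sums and products. Galois representations with the same class are isomorphic, by Chebotarev and Brauer--Nesbitt. If $x_v=\sum_\alpha m_{v,\alpha}[\alpha]$, put
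\[
L^S(s,x)=\prod_{v\notin S}\prod_\alpha(1-\alpha q_v^{-s})^{-m_{v,\alpha}}.
\]

Let $\cA\subset\cR$ be the additive group generated by the unitary cuspidal representations of all $\GL_m$, $m\ge1$. Let $\cA^2\supset\cA$ be the additive group generated by products of two elements of $\cA$. Both are stable under duality and under multiplication by unitary Hecke characters. For $x\in\cA^2$ put
\[
\langle x\rangle=-\operatorname{ord}_{s=1}L^S(s,x).
\]
By Theorem \ref{RS} this is defined and independent of $S$ for large $S$.

\begin{lemma}\label{poles}
The map $\langle\,\cdot\,\rangle:\cA^2\to\ZZ$ is additive and has the following properties.
\begin{enumerate}
\item For unitary cuspidal $\pi_1,\pi_2$, the number $\langle\pi_1\pi_2^\vee\rangle$ is $1$ if $\pi_1\simeq\pi_2$ and $0$ otherwise.
\item $\langle x^\vee\rangle=\langle x\rangle$.
\item Given $x$, only finitely many unitary Hecke characters $\psi$ satisfy $\langle x\psi\rangle\ne0$.
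\end{enumerate}
\end{lemma}
\begin{proof}
Additivity is clear, and (1) is Theorem \ref{RS}. It suffices to check (2) and (3) for $x=\pi_1\pi_2^\vee$. Then (2) follows from (1). In (3), two distinct such $\psi$ differ by a self-twist of $\pi_1$. If $\pi_1$ lives on $\GL_m$, a self-twist has order dividing $m$ and is unramified wherever $\pi_1$ is. There are finitely many such characters.
\end{proof}

We may only twist by unitary characters, so we need the following substitute for the Ramanujan conjecture.

\begin{lemma}\label{unitary}
Let $\pi$ be unitary cuspidal on $\GL_n$ with $n\le4$, and let $1\le k\le n$. Let $\chi$ be a Hecke character such that $\chi(v)$ is an eigenvalue of $\wedge^kt_v(\pi)$ for almost all $v$. Then $\chi$ is unitary.
\end{lemma}
\begin{proof}
Every $\wedge^j\pi$ lies in $\cA$, by Theorem \ref{lifts} and the identity $\wedge^{n-1}\pi=\omega_\pi\pi^\vee$. Put $B_v=1+\max_{0\le j\le n}|\tr\wedge^jt_v(\pi)|$. By Theorem \ref{RS}, the series $\sum_vB_v^2q_v^{-s}$ converges for every $s>1$.

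Since $|\det t_v(\pi)|=1$, Cauchy's bound for the roots of a polynomial gives $|\alpha|^{\pm1}\le B_v$ for each eigenvalue $\alpha$ of $t_v(\pi)$. Write $|\chi(v)|=q_v^\delta$, with $\delta$ independent of $v$. Then $B_v\ge q_v^{|\delta|/k}$ for almost all $v$. As $\sum_vq_v^{-1}$ diverges, $\delta=0$.
\end{proof}

\section{Locally Algebraic Characters}\label{locally}

A character of $\Gamma_K$ is locally algebraic if and only if it is Hodge--Tate above $p$, and it is then attached to an algebraic Hecke character \cite[Chapter III]{Serre}. We use the following special case of a theorem of B\"ockle and Hui.

\begin{theo}[{\cite[Theorem 1.1]{BH1}}]\label{BH}
If the Frobenius characteristic polynomials of a semisimple $p$-adic representation of a number field have coefficients in one number field, then its one-dimensional summands are locally algebraic.
\end{theo}

The arithmetic hypothesis enters only through the next lemma.

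\begin{lemma}\label{Hecke}
Let $\rho$ be arithmetic and let $L/K$ be finite. Every one-dimensional summand of $(\rho^{\otimes i}\otimes(\rho^\vee)^{\otimes j})|_{\Gamma_L}$ is attached to an algebraic Hecke character of $L$.
\end{lemma}
\begin{proof}
Semisimplicity and each of the two alternatives in the definition of ``arithmetic'' are preserved by these operations. In the first alternative apply Theorem \ref{BH}. In the second, a character with integral Sen weights is Hodge--Tate.
\end{proof}

\section{Irreducibility in the Non-self-dual Case}\label{nsd}

The two propositions of this section apply to all cuspidal representations, algebraic or not.

\subsection{The $(n-1,1)$-case}

\begin{prop}\label{line}
Let $\pi$ be cuspidal on $\GL_n$ with $2\le n\le4$. Let $\chi$ be a Hecke character such that $\chi(v)$ is an eigenvalue of $t_v(\pi)$ for almost all $v$. Then $n=3$, and $\pi\otimes\chi^{-1}\simeq\Ad f$ for a non-dihedral cuspidal $f$.
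\end{prop}
\begin{proof}
Twisting $\pi$ and $\chi$ together, we may assume that $\pi$ is unitary. Then $\chi$ is unitary by Lemma \ref{unitary}, so we may also assume that $\chi=1$. If $\alpha_1,\dots,\alpha_n$ are the eigenvalues of $t_v(\pi)$, then $\prod_i(1-[\alpha_i])=0$ in $\ZZ[\CC^\times]$. Hence
\[
\sum_{j=0}^n(-1)^j\wedge^j\pi=0\quad\text{in }\cR.
\]
Apply $\langle\,\cdot\,\rangle$. For $n=2$ we get $1+\langle\omega_\pi\rangle=0$. For $n=4$ we get $1+\langle\wedge^2\pi\rangle+\langle\omega_\pi\rangle=0$. Both are impossible, since each bracket is non-negative.

For $n=3$ the relation is $1-\pi+\omega_\pi\pi^\vee-\omega_\pi=0$. Applying $\langle\,\cdot\,\rangle$ gives $\omega_\pi=1$, and the relation becomes $\pi=\pi^\vee$. Now use Theorem \ref{classification}(1).
\end{proof}

\subsection{The $(2,2)$-case}

\begin{prop}\label{plane}
Let $\pi$ be cuspidal on $\GL_4$. Let $\chi$ be a Hecke character such that $\chi(v)$ is an eigenvalue of $\wedge^2t_v(\pi)$ for almost all $v$, and put $\nu=\omega_\pi\chi^{-2}$. Then $\pi\simeq\pi^\vee\otimes\chi\nu^j$ for some $j\in\ZZ$.
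\end{prop}
\begin{proof}
The statement is unchanged on replacing $(\pi,\chi)$ by $(\pi\otimes\psi,\chi\psi^2)$. So we may assume that $\pi$ is unitary. Then $\chi$ and $\nu$ are unitary by Lemma \ref{unitary}.

At almost every $v$, divide the eigenvalues of $t_v(\pi)$ into a pair $a_v$ with product $\chi(v)$ and a pair $b_v$ with product $(\chi\nu)(v)$. In $\cR$ we have
\[
\pi=a+b,\qquad a^\vee=\chi^{-1}a,\qquad b^\vee=(\chi\nu)^{-1}b,\qquad ab=\wedge^2\pi-\chi-\chi\nu.
\]
In particular $ab\in\cA$. The first three equalities give
\[
\pi-\chi\nu\,\pi^\vee=(1-\nu)a,\qquad\pi-\chi\,\pi^\vee=(1-\nu^{-1})b.
\]
Multiply these, divide by $\chi$, and put $y=\chi^{-1}\pi^2$. The result is the following identity in $\cA^2$:
\begin{equation}\label{key}
y+\nu y^\vee-(1+\nu)\pi\pi^\vee=(1-\nu)(1-\nu^{-1})\chi^{-1}ab.
\end{equation}

Let $X$ be the group of Hecke characters generated by $\nu$, which may be finite or infinite. For $x\in\cA^2$ put
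\[
M(x)=\sum_{\psi\in X}\langle x\psi\rangle.
\]
By Lemma \ref{poles} the sum has finitely many non-zero terms, $M$ is additive, and $M(\nu x)=M(x)=M(x^\vee)$. Thus $M$ kills the right side of \eqref{key}, and we obtain
\[
M(y)=M(\pi\pi^\vee)\ge\langle\pi\pi^\vee\rangle=1.
\]
So $\langle\pi^2\chi^{-1}\psi\rangle\ne0$ for some $\psi\in X$. By Lemma \ref{poles}(1), this means that $\pi\simeq\pi^\vee\otimes\chi\psi^{-1}$.
\end{proof}

\begin{cor}\label{mainIrr}
Let $\rho$ be an arithmetic representation attached to a cuspidal representation $\pi$ of $\GL_n(\AA_K)$ with $n\le4$. If $\rho$ is reducible, then one of the following holds.
\begin{enumerate}
\item $n=3$ and $\pi\simeq\Ad f\otimes\chi$, with $f$ non-dihedral and $\chi$ algebraic.
\item $n=4$ and $\rho=\sigma\oplus\tau$, with $\sigma$ and $\tau$ irreducible of dimension two. There is an algebraic Hecke character $\mu$ with $\pi\simeq\pi^\vee\otimes\mu$.
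\end{enumerate}
In particular, $\rho$ is irreducible if $\pi$ is not essentially self-dual.
\end{cor}
\begin{proof}
If $\rho$ has a one-dimensional summand, Lemma \ref{Hecke} and Proposition \ref{line} give (1). Otherwise $\rho=\sigma\oplus\tau$ as in (2). The characters $\det\sigma$ and $\det\tau$ are summands of $\wedge^2\rho$, so they are attached to algebraic Hecke characters $\chi$ and $\eta$, and $\omega_\pi=\chi\eta$. Proposition \ref{plane} gives (2) with $\mu=\chi(\eta/\chi)^j$.
\end{proof}

\section{Self-dual Representations and Applications}\label{sd}

\subsection{Constraints on the summands}
In this subsection we are in case (2) of Corollary \ref{mainIrr}. Write $\pi=\pi_0\otimes|\det|^t$ with $\pi_0$ unitary and $t$ real. Let $a=\sigma|\cdot|^{-t}$ and $b=\tau|\cdot|^{-t}$ in $\cR$, so that $\pi_0=a+b$. The products of the pairs $a_v$ and $b_v$ are given by Hecke characters, which we now call $\chi$ and $\eta$. They are unitary by Lemma \ref{unitary}. As before,
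\begin{equation}\label{ab}
ab=\wedge^2\pi_0-\chi-\eta\in\cA.
\end{equation}

\begin{lemma}\label{notTwist}
The representation $\tau$ is not a twist of $\sigma$.
\end{lemma}
\begin{proof}
Suppose that $\tau\simeq\sigma\otimes\xi$. Then $\xi$ occurs in $\rho\otimes\rho^\vee$, so it is attached to a Hecke character. This character is unitary because $\xi^2=\eta/\chi$. The element $z=aa^\vee=(\chi\xi)^{-1}ab$ lies in $\cA$ and equals its dual. Since $\pi_0=(1+\xi)a$, Lemma \ref{poles} gives
\[
1=\langle\pi_0\pi_0^\vee\rangle=\langle(2+\xi+\xi^{-1})z\rangle=2\langle z\rangle+2\langle\xi z\rangle.
\]
The right side is even, a contradiction.
\end{proof}

\begin{lemma}\label{notAut}
Neither $\sigma$ nor $\tau$ is automorphic, and neither has a self-twist.
\end{lemma}
\begin{proof}
By symmetry we consider only $\sigma$. Suppose that $a$ is the class of an isobaric representation $f$ of $\GL_2$. Proposition \ref{line}, applied to $\pi_0$, shows that $f$ is cuspidal. It is unitary because $\omega_f=\chi$.

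Put $S_k=\Sym^kf$. We have $a^2=S_2+\chi$ and $aS_2^\vee=\chi S_3^\vee+a^\vee$. Substituting $b=\pi_0-a$ in \eqref{ab} gives $a\pi_0+\eta=\wedge^2\pi_0+S_2$. Multiplication by $S_2^\vee$ yields
\[
\pi_0\,\chi S_3^\vee+\pi_0a^\vee+\eta S_2^\vee=(\wedge^2\pi_0)S_2^\vee+S_2S_2^\vee.
\]
Every term lies in $\cA^2$, and $\langle\pi_0a^\vee\rangle=0$. Hence
\[
\langle\pi_0\,\chi S_3^\vee\rangle\ge\langle S_2S_2^\vee\rangle-m,
\]
where $m$ is the multiplicity of $\eta$ in the isobaric sum $S_2$. The right side is positive, since $\langle S_2S_2^\vee\rangle$ is at least $m^2+1$ if $m<3$, and equals $9$ if $m=3$. Comparing degrees, we conclude that $\pi_0\simeq S_3\otimes\chi^{-1}$. It follows that $\rho\simeq\Sym^3\sigma\otimes(\det\sigma)^{-1}$.

In particular $S_3$ is cuspidal, so $f$ is not dihedral and $\sigma$ has no self-twist. Thus $\ad^0\sigma$ contains no character and is irreducible. The multiplicity of $\sigma$ in $\sigma\otimes\ad^0\sigma$ is therefore
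\[
\dim\Hom_{\Gamma_K}(1\oplus\ad^0\sigma,\ad^0\sigma)=1.
\]
On the other hand,
\[
\sigma\otimes\ad^0\sigma\simeq\sigma\oplus(\Sym^3\sigma\otimes(\det\sigma)^{-1})\simeq\sigma\oplus\rho
\]
contains $\sigma$ at least twice. So $\sigma$ is not automorphic.

If $\sigma$ had a self-twist, it would be induced from a character of $\Gamma_L$ with $[L:K]=2$. By Lemma \ref{Hecke} this character comes from a Hecke character. Quadratic automorphic induction \cite{AC} would then make $\sigma$ automorphic.
\end{proof}

\begin{theo}\label{selfdual}
In case (2) of Corollary \ref{mainIrr} we have $\det\sigma=\det\tau=\mu$, and neither summand is automorphic. The representation $\pi$ has no self-twist. It is either primitive symplectic or of the form $f\boxtimes g$ with $f,g$ non-dihedral.
\end{theo}
\begin{proof}
By Lemmas \ref{notTwist} and \ref{notAut}, a twist $\sigma\otimes\xi$ occurs in $\rho$ only if $\xi=1$, and likewise for $\tau$. A self-twist of $\pi$ has finite order and gives a self-twist of $\rho$, so there is none. Since $\rho\simeq\rho^\vee\otimes\mu$ contains $\sigma\otimes\mu(\det\sigma)^{-1}$, we get $\det\sigma=\mu$. In the same way $\det\tau=\mu$. Thus $\omega_\pi=\mu^2$, and $\mu$ is the only character with $\pi\simeq\pi^\vee\otimes\mu$.

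Apply Theorem \ref{classification}(2). At almost every inert place, an Asai transfer has Satake eigenvalues $\alpha,\beta,\pm\sqrt{\alpha\beta}$, and its duality character has value $\alpha\beta$. This would give $\omega_\pi(v)=-\mu(v)^2$, a relation preserved by twisting. So $\pi$ is not a twist of an Asai transfer. If $\pi=f\boxtimes g$, then $f$ and $g$ are not dihedral, as $\pi$ has no self-twist.

It remains to exclude twists of symmetric cubes. Let $\cG$ be the Zariski closure of $\rho(\Gamma_K)$, and let $P$ be its image in $\PGL_2\times\PGL_2$. Each projection of $P$ is finite or all of $\PGL_2$, because $\sigma$ and $\tau$ are irreducible without self-twist.

Suppose that both projections are finite. Since $\det\sigma=\det\tau$, the representation $\rho\otimes\rho^\vee$ then has finite image. Its Artin $L$-function has a pole of order $\dim\End_{\Gamma_K}(\rho)\ge2$ at $s=1$, contradicting $\langle\pi_0\pi_0^\vee\rangle=1$. So $P$ is infinite. By Lemma \ref{notTwist} it is not the graph of an automorphism of $\PGL_2$. Goursat's lemma now shows that $P$ contains one of the two factors.

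Taking commutators, we see that $\cG$ contains $\SL_2\times1$ or $1\times\SL_2$. In particular it has an element with eigenvalues $2,\frac12,1,1$. If $\pi$ were a twist of a symmetric cube, the eigenvalues of almost every Frobenius would form a geometric progression in some order. This condition is Zariski closed, so it would hold on all of $\cG$. But a geometric progression with a repeated term has a root of unity as its ratio, and $2,\frac12,1,1$ cannot be arranged in this way.
\end{proof}

This completes the proof of Theorem A.

\subsection{Totally real and CM fields}
For regular algebraic representations, adjoint lifts and tensor products reduce to $\GL_2$. The twisting argument below is standard; compare \cite{Pat}.

\begin{lemma}\label{adjoint}
Let $K$ be totally real or CM. Let $f$ be a non-dihedral cuspidal representation of $\GL_2(\AA_K)$ such that $\Ad f$ is regular algebraic. Then the Galois representation attached to $\Ad f$ is irreducible.
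\end{lemma}
\begin{proof}
Quadratic base change preserves the cuspidality of $f$ and of $\Ad f$ \cite{AC}. So we may assume that $K$ is an imaginary CM field. Write the parameter of $f$ at an infinite place $v$ as $\theta_v\oplus\theta_v'$. Regularity and Clozel's purity lemma \cite[Lemme 4.9]{Cl90} give $(\theta_v/\theta'_v)(z)=(z/\bar z)^{k_v}$ for a non-zero integer $k_v$.

The character $\prod_v\theta_v/\theta_v'$ is trivial on the units of the maximal totally real subfield, which have finite index in $\mathcal O_K^\times$. The character $\prod_v\theta_v\theta_v'$ is the infinite part of $\omega_f$, so it is also trivial on a subgroup of finite index. The same is therefore true of $\prod_v\theta_v$. By Weil's criterion \cite{Weil}, there is a Hecke character $\xi$ with this infinite part.

Now $f\otimes\xi^{-1}|\cdot|^{1/2}$ is regular algebraic, so an arithmetic representation $r$ is attached to $f\otimes\xi^{-1}$. It is irreducible by Corollary \ref{mainIrr}, and it has no self-twist. Hence $\ad^0r$, which is attached to $\Ad f$, is irreducible.
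\end{proof}

An algebraic representation is \emph{weakly regular} if no exponent of its infinitesimal character occurs more than twice at any embedding of $K$. For an essentially conjugate self-dual representation, \emph{oddness} is the sign condition on the Asai $L$-function in \cite[\S9.1]{FP}. In both cases of the next corollary the Galois representations exist and are arithmetic, by \cite{Cl90,HLTT,Sch} and by \cite[\S9]{FP} respectively.

\begin{cor}\label{applications}
Let $\pi$ be a cuspidal representation of $\GL_n(\AA_K)$ with $n\le4$. Its Galois representation is irreducible for every $p$ and every $\iota$ in each of the following cases.
\begin{enumerate}
\item $K$ is totally real or CM, and $\pi$ is regular algebraic and not primitive symplectic.
\item $K$ is CM, and $\pi$ is algebraic, weakly regular, odd and essentially conjugate self-dual. If $n=4$, it is not essentially self-dual.
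\end{enumerate}
\end{cor}
\begin{proof}
Replace $\pi$ by $\pi\otimes|\det|^{(1-n)/2}$, and suppose that the attached representation $\rho$ is reducible.

If $n=3$, then $\pi\simeq\Ad f\otimes\chi$ with $\chi$ algebraic. At each embedding the exponents of $\Ad f$ are $k,0,-k$ for an integer $k$. Weak regularity forces $k\ne0$, so Lemma \ref{adjoint} gives a contradiction.

If $n=4$, then Theorem \ref{selfdual} leaves only case (1), with $\pi=f\boxtimes g$ and $\mu=\omega_f\omega_g$. At each embedding the exponents of $\pi$ are the sums $u_i+u'_j$ of exponents of $f$ and $g$. They are distinct and differ by integers. So $\Ad f$ and $\Ad g$ are regular algebraic. The representation $\wedge^2\rho\otimes\mu^{-1}$ is attached to $\Ad f\boxplus\Ad g$. By Lemma \ref{adjoint} it has no one-dimensional summand. But it contains $\det\sigma\otimes\mu^{-1}$.
\end{proof}

\begin{rem}\label{limit}
The self-dual cases of Propositions \ref{line} and \ref{plane} do occur. Semisimple elements of $\mathrm{SO}_3$ have the eigenvalue $1$, and those of $\mathrm{SO}_4$ and $\mathrm{Sp}_4$ have eigenvalues $x^{\pm1},y^{\pm1}$. So the splitting of Satake parameters alone cannot exclude the exceptions in Theorem A.

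By Lemma \ref{notAut}, automorphy of one summand would suffice when $n=4$. For example, let $K=\QQ$, let $\mu$ be odd, and let $\rho$ be de Rham with Hodge--Tate weights not all equal. As $\det\sigma=\det\tau$, one summand is then irreducible, odd and de Rham with distinct weights. Such a representation is modular up to twist by the Fontaine--Mazur conjecture for $\GL_2/\QQ$; see the introduction of \cite{Th} for the literature when $p\ge3$, and the preprint \cite{OAI} for $p=2$. So a reducible $\rho$ of this kind does not exist.
\end{rem}

\section{The Monodromy Group over $\Qb$}\label{Lie}

\begin{prop}\label{SL}
Let $K$ be any number field and $n\in\{3,4\}$. Let $\pi$ be a cuspidal representation of $\GL_n(\AA_K)$ that is not essentially self-dual, has no self-twist, and is not monomial. Let $\rho$ be arithmetic and attached to $\pi$. Then either $\rho$ has finite projective image, or the Zariski closure $\cG$ of its image contains $\SL_n$.
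\end{prop}
\begin{proof}
By Corollary \ref{mainIrr}, $\rho$ is irreducible. It has no self-twist. Also $\cG$ preserves no non-degenerate bilinear form up to scalars. Indeed, the multiplier would be a summand of $\rho\otimes\rho$, and Lemma \ref{Hecke} would make $\pi$ essentially self-dual.

Let $e$ be the number of isotypic components of the restriction of $\rho$ to $\cG^\circ$. By Clifford theory, $e$ divides $n$ and $\rho$ is induced from a subgroup of index $e$. If $e=n$, then $\pi$ is monomial by Lemma \ref{Hecke}. If $e=2$, then $\rho$ has a self-twist. So $e=1$, and the restriction is a multiple of one irreducible representation $W$.

If $\dim W=1$, then $\cG^\circ$ consists of scalars and the projective image is finite. If $\dim W=2$, then $n=4$ and $\cG$ normalizes $\End(W)\otimes1$. By Skolem--Noether it lies in $\GL_2\otimes\GL_2$, which preserves a symmetric form up to scalars. This is excluded.

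Finally, if $\dim W=n$, then $(\cG^\circ)^{\mathrm{der}}$ is an irreducible semisimple subgroup of $\SL_n$. The proper ones are $\mathrm{SO}_3$ for $n=3$, and $\mathrm{SO}_4$, $\mathrm{Sp}_4$ and $\Sym^3\SL_2$ for $n=4$. Each fixes a unique line of bilinear forms, and its normalizer preserves that line. So these are excluded too.
\end{proof}

We recall the local information available in the regular algebraic case. For totally real $K$ it follows from the CM case by quadratic base change.

\begin{theo}[{\cite[\S1.2]{AHTW}, \cite{Var}}]\label{LGC}
Let $\pi$ be RAC over a totally real or CM field. Its Galois representations are de Rham, with distinct Hodge--Tate weights at each embedding, and these weights are bounded independently of $p$. They are crystalline at every $v\mid p$ where $\pi_v$ is unramified. At $v\nmid p$, their semisimplified Weil--Deligne representations are those given by the local Langlands correspondence.
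\end{theo}

Distinct Hodge--Tate weights exclude a finite projective image. Therefore:

\begin{cor}\label{SLregular}
Under the hypotheses of Theorem B, the Zariski closure of the image of every Galois representation of $\pi$ contains $\SL_n$.
\end{cor}

\begin{rem}\label{monomial}
Suppose that $K$ is totally real and that the Galois representation of a RAC representation $\pi$ is induced from a character of a quartic extension $L$. The infinity type of an algebraic Hecke character depends only on the restriction of an embedding to the largest CM or totally real subfield, and it is constant if that subfield is totally real. Distinctness of the weights thus forces $L$ to be an imaginary CM field. Its real subfield is quadratic over $K$, so $\pi$ has a self-twist. In this setting, then, the case $e=n$ above cannot occur, and the monomial hypothesis can be dropped.
\end{rem}

\section{The Global Monodromy Group}\label{big}

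Let $\pi$ be as in Theorem B, and put $t_v=t_v(\pi\otimes|\det|^{(1-n)/2})$. By \cite[Theorem 1.3]{BH2}, there is a finite Galois extension $E\subset\CC$ of $\QQ$ over which the compatible system is realized:
\[
\rho_{\pi,p}:\Gamma_K\to\GL_n(E\otimes\QQ_p).
\]
Let $G_p$ be the Zariski closure of the image in $(\Res_{E/\QQ}\GL_n)_{\QQ_p}$, and put $D_p=(G_p^\circ)^{\mathrm{der}}$. Each embedding $\lambda:E\to\Qb$ gives a representation $\rho_\lambda$, to which Corollary \ref{SLregular} applies.

\subsection{The field fixed by the extra-twists}
Let $\mathcal C$ be the ring of conjugation-invariant regular functions on $\PGL_{n,\QQ}$. Put $\phi^*(g)=\phi(g^{-1})$. This involution of $\mathcal C$ is non-trivial, because $n\ge3$. For a finite set $S$ containing the ramified places, define
\begin{align*}
F'&=\QQ(\phi(t_v):\phi\in\mathcal C,\ v\notin S),\\
F&=\QQ(\phi(t_v):\phi\in\mathcal C,\ \phi=\phi^*,\ v\notin S).
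\end{align*}
These are subfields of $E$. We fix $S$ so large that enlarging it changes neither field.

\begin{lemma}\label{fields}
Let $\lambda,\lambda':E\to\Qb$, and let $P\subset\PGL_n\times\PGL_n$ be the Zariski closure of the projective image of $(\rho_\lambda,\rho_{\lambda'})$.
\begin{enumerate}
\item If $\lambda|_F\ne\lambda'|_F$, then $P$ is the whole product. Otherwise $P$ is the graph of an automorphism, which is inner exactly when $\lambda|_{F'}=\lambda'|_{F'}$.
\item $F$ is totally real, and $F'$ is a totally imaginary quadratic extension of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both projections of $P$ are surjective. By Goursat's lemma, $P$ is the whole product or the graph of an automorphism. An inner automorphism acts trivially on $\mathcal C$, and an outer one acts by $*$.

By Chebotarev, $\lambda$ and $\lambda'$ agree on $F'$ exactly when $\phi(g)=\phi(g')$ for all $(g,g')\in P$ and all $\phi\in\mathcal C$. They agree on $F$ exactly when this holds for all $\phi=\phi^*$. The function $\tr(g)\tr(g^{-1})$ is non-constant and fixed by $*$, so (1) follows. As $\mathrm{Out}(\PGL_n)$ has order two, (1) also gives $[F':F]\le2$.

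For $\gamma\in\mathrm{Aut}(\CC)$, the classes $\gamma(t_v)$ are the Satake classes of a cuspidal representation \cite[Th\'eor\`eme 3.13]{Cl90}. Such a representation is unitary up to twist, so
\[
\overline{\gamma(\phi(t_v))}=\gamma(\phi^*(t_v)).
\]
Hence $F$ is totally real. By Zariski density, $\phi(t_v)\ne\phi^*(t_v)$ for some $\phi$ and some $v\notin S$. Hence $F'$ has no real embedding.
\end{proof}

By (1), an element $\gamma\in\mathrm{Gal}(E/\QQ)$ fixes $F$ exactly when $\rho_{\lambda\gamma}$ is a twist of $\rho_\lambda$ or of $\rho_\lambda^\vee$. So $F$ is the field fixed by the extra-twists. Let $H^*/F$ be the quasi-split special unitary group in $n$ variables for $F'/F$.

\begin{prop}\label{inner}
For every $p$ we have $D_p\simeq\prod_{\fp\mid p}\Res_{F_\fp/\QQ_p}H_\fp$, where $\fp$ runs over the places of $F$ above $p$ and $H_\fp$ is an inner form of $H^*_{F_\fp}$. Moreover $\rho_{\pi,p}(\Gamma_{K^{\mathrm{ab}}})\subset D_p(\QQ_p)$.
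\end{prop}
\begin{proof}
Over $\Qb$, the group $D_p$ is a semisimple subgroup of $\prod_\lambda\SL_n$ that surjects onto each factor. The projection indexed by $\lambda$ is non-trivial on exactly one simple factor of $D_p$. It is an isomorphism on that factor, since $\SL_n$ is simply connected. Thus $D_p$ is geometrically a direct product of copies of $\SL_n$.

By Lemma \ref{fields}, two embeddings select the same simple factor exactly when they agree on $F$. They give isomorphic representations of this factor exactly when they agree on $F'$, and dual representations otherwise. So the components of the Dynkin diagram of $D_p$ are indexed by $\Hom(F,\Qb)$, and their end vertices by $\Hom(F',\Qb)$.

These indexings respect $\Gamma_{\QQ_p}$, because $\gamma\in\Gamma_{\QQ_p}$ carries the projection indexed by $\lambda$ to the one indexed by $\gamma\lambda$. Hence $D_p$ and $(\Res_{F/\QQ}H^*)_{\QQ_p}$ are simply connected groups with the same Galois action on the Dynkin diagram. They are therefore inner forms of each other, which proves the first claim.

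Lemma \ref{fields}(1) also shows that the image of $G_p$ in $\prod_\lambda\PGL_n$ lies in a product of twisted diagonals, one for each embedding of $F$. This product is the image of $D_p$. So $G_p$ lies in the product of $D_p$ and the centre of $\prod_\lambda\GL_n$, and its commutators lie in $D_p$.
\end{proof}

\subsection{Gluing the local groups}
We need two further results.

\begin{theo}[{\cite[Theorem 1.2]{Hui23}}]\label{residual}
Consider a semisimple $E$-rational compatible system of a number field. Suppose that, for almost all places of $E$, the residual representations satisfy the following conditions.
\begin{enumerate}
\item[(a)] After a fixed cyclotomic twist, their tame inertia weights lie in a fixed interval $[0,N]$.
\item[(b)] Over a fixed finite extension, inertia acts unipotently at all places away from the residue characteristic.
\end{enumerate}
Then, for almost all places of $E$, every absolutely irreducible subrepresentation whose monodromy group has only simple factors of type $A$ is residually absolutely irreducible.
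\end{theo}

\begin{theo}[{\cite[Proposition 2.6]{Kot}, \cite[\S2]{Cl91}}]\label{Hasse}
Suppose that an inner form of $H^*$ is given at each place of $F$, and that almost all of them are quasi-split. If $n$ is odd, they are the localizations of an inner form of $H^*$ over $F$. If $n$ is even, each local form has an invariant in $\ZZ/2\ZZ$, which is zero for the quasi-split form, and the same conclusion holds when these invariants have sum zero. At a real place the invariant of $\mathrm{SU}(r,n-r)$ is $n/2-r$ modulo $2$.
\end{theo}

\begin{prop}\label{quasisplit}
The group $H_\fp$ is quasi-split for almost all $\fp$.
\end{prop}
\begin{proof}
By Corollary \ref{SLregular}, the representations $\ad^0\rho_\lambda$ are irreducible with monodromy group $\PGL_n$. They form a compatible system. It satisfies (a) by Theorem \ref{LGC} and Fontaine--Laffaille theory, and it satisfies (b) by the last assertion of Theorem \ref{LGC}. So $\ad^0\bar\rho_\lambda$ is irreducible for all $\lambda$ once $p$ is large. Fix such a $p>n$, unramified in $F'$.

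The $\Gamma_{K^{\mathrm{ab}}}$-invariants of $\ad^0\bar\rho_\lambda$ form a subrepresentation on which $\Gamma_K$ acts through an abelian group. They must therefore vanish. By Clifford's theorem and Schur's lemma, $\bar\rho_\lambda$ is irreducible on $\Gamma_{K^{\mathrm{ab}}}$.

Let $\fp\mid p$, and let $k$ be the completion of $F'$ at a place above $\fp$. There is a central simple $k$-algebra $B$ of degree $n$ such that $H_\fp=\SL_1(B)$ if $\fp$ splits in $F'$, and $H_\fp=\mathrm{SU}(B,\dagger)$ for a unitary involution $\dagger$ if $\fp$ is inert. Let $\Delta\subset H_\fp(F_\fp)\subset B^\times$ be the image of $\Gamma_{K^{\mathrm{ab}}}$, which is compact. After splitting $B$ over $\Qb$, its tautological representation is the restriction of some $\rho_\lambda$ or of its dual.

By Burnside's theorem, the reduction of $\Delta$ spans the full matrix algebra. So there are $\delta_1,\dots,\delta_{n^2}\in\Delta$ such that the matrix of reduced traces $\mathrm{Trd}(\delta_i\delta_j)$ has unit determinant. The order $\Lambda=\mathcal O_k[\Delta]$ thus has unit discriminant. It follows that $B\simeq M_n(k)$ and $\Lambda=\End(N)$ for a lattice $N\subset k^n$. This settles the split case.

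In the inert case, $\dagger$ is the adjoint involution of a Hermitian form. It preserves $\Lambda$, since $\delta^\dagger=\delta^{-1}$ for $\delta\in\Delta$. The dual lattice of $N$ is then stable under $\Lambda$, so it is a scalar multiple of $N$. As $k/F_\fp$ is unramified, we can rescale the form to make $N$ self-dual. A Hermitian space with a self-dual lattice over an unramified extension has a quasi-split unitary group.
\end{proof}

\begin{theo}\label{global}
There is an inner form $H$ of $H^*$ over $F$ such that $D_p\simeq(\Res_{F/\QQ}H)\times_\QQ\QQ_p$ for every prime $p$. Its signatures can be prescribed at all real places if $n=3$, and at all but one if $n=4$.
\end{theo}
\begin{proof}
At the finite places take the groups $H_\fp$ of Proposition \ref{inner}. Almost all are quasi-split by Proposition \ref{quasisplit}. At the real places take the prescribed forms. If $n=4$, choose $\mathrm{SU}(2,2)$ or $\mathrm{SU}(3,1)$ at the remaining real place so that the invariants have sum zero. Theorem \ref{Hasse} provides $H$, and Proposition \ref{inner} identifies its localizations with the groups $D_p$.
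\end{proof}

Since $F'\ne F$, the group $H$ is an outer form of $\SL_n$. This proves Theorem B.

\end{document}
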